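\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Largest holes]{Largest holes in the zero sets of Gaussian analytic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the largest discs that contain no zero of a Gaussian holomorphic section over a compact Riemann surface. After an explicit centering and rescaling, which do not depend on the surface, their radii and centers converge to a Poisson point process. In particular, the covering radius of the zeros has Gumbel fluctuations. The main input is an asymptotic formula, with relative error $o(1)$, for the hole probability of the Gaussian Entire Function. We also find the limit of the zeros that remain in the forbidden region around a large hole.
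\end{abstract}

\maketitle

\section{Introduction}

Let $L$ be a Hermitian holomorphic line bundle of degree one over a compact Riemann surface $M$, with positive curvature form $\omega/\pi$. We measure distances in the K\"ahler metric $\omega$, for which $M$ has area $\pi$. Let $Z_n$ be the set of the $n$ zeros of a Gaussian holomorphic section of $L^n$ (see \S\ref{sec:kernel}). On the round sphere, these are the zeros of the $\operatorname{SU(2)}$ random polynomial.

Feng and Yao \cite{FY} showed that the smallest distances in $Z_n$ are of order $n^{-3/4}$ and have a universal Poisson limit. This article concerns the opposite extreme. By a \emph{hole} we mean a geodesic disc whose center $z$ is a local maximum of $\dist(\cdot,Z_n)$ and whose radius is $\dist(z,Z_n)$. We list the radii of the holes as $R_1\geq R_2\geq\cdots$. Thus $R_1$ is the covering radius of $Z_n$. Put
\begin{equation}\label{defpi}
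\Pi(r)=\prod_{k\geq1}\Big(1+\frac{r^{2k}}{k!}\Big)^{-1},\qquad
\mathcal E=\prod_{j\geq1}(1-e^{-j}),\qquad \kappa=\frac{\mathcal E}{e}=0.1855\ldots
\end{equation}
For large $n$, let $r_n$ be the largest solution of
\begin{equation}\label{defrn}
\frac n4\,\kappa\, e^4r^6\,\Pi(r)=1 .
\end{equation}
We record the rescaled radii and the centers of the holes in the point process
$$
\mathcal L_n=\sum_{z}\delta_{\left(e^2r_n^3(\sqrt n\dist(z,Z_n)-r_n),\ z\right)}.
$$

\begin{thm}\label{main}
As $n\to\infty$, the process $\mathcal L_n$ converges in distribution to the Poisson point process $\mathcal L$ on $(-\infty,\infty]\times M$ with
$$
\E\,\mathcal L([x,\infty]\times U)=e^{-x}\int_U\frac\omega\pi
$$
for all $x\in\mathbb R$ and all Borel sets $U\subseteq M$.
\end{thm}

The law of each of the largest holes follows at once.

\begin{cor}\label{cor}
For fixed $k\geq1$, the variable $e^2r_n^3(\sqrt nR_k-r_n)$ converges in distribution to the law with density
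$$
\frac{e^{-kx-e^{-x}}}{(k-1)!}.
$$
The center of the corresponding hole is asymptotically independent of this variable, with law $\omega/\pi$.
\end{cor}

The expansion in Theorem \ref{hole} below gives
$$
e\,r_n^2=2\sqrt{\log n}+\tfrac12\log\log n+\log(4\pi)-1+o(1).
$$
So the covering radius is asymptotic to $\sqrt{2/e}\,(\log n)^{1/4}n^{-1/2}$, and its fluctuations are of order $(\log n)^{-3/4}n^{-1/2}$.

There is a parallel statement for the Gaussian Entire Function (GEF)
$$
g(z)=\sum_{k\geq0}\xi_k\frac{z^k}{\sqrt{k!}},
$$
where the $\xi_k$ are independent standard complex Gaussian variables. Write $B(r)=\{|z|\leq r\}$, and let $\delta_g(z)$ be the distance from $z$ to the zeros of $g$.

\begin{thm}\label{maingef}
Define $r_n$ by \eqref{defrn} with $n=R^2$. Let $z$ run over the local maxima of $\delta_g$ in $B(R)$. As $R\to\infty$, the points $(e^2r_n^3(\delta_g(z)-r_n),z/R)$ converge in distribution to the Poisson point process on $(-\infty,\infty]\times B(1)$ with intensity $e^{-x}dx\,dA/\pi$, where $dA$ is area measure.
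\end{thm}

The centering \eqref{defrn} comes from the probability of the \emph{hole event}
$$
H(r)=\{g\text{ has no zero in }B(r)\}.
$$
Sodin and Tsirelson \cite{ST} proved that $-\log\P(H(r))$ is of order $r^4$, and Nishry \cite{N} found the leading term. The best previous estimate known to us is that of Ghosh and Nishry \cite{GN}, namely $-\log \P(H(r))=e^2r^4/4+O(r^2\log^2r)$. Theorem \ref{main} requires an error $o(1)$.

\begin{thm}\label{hole}
As $r\to\infty$,
$$
\P(H(r))=(\kappa+o(1))\,\Pi(r).
$$
More explicitly, with $\vartheta(y)=\sum_{j\in\mathbb Z}e^{-(j-y)^2/2}$ and $\zeta$ the Riemann zeta function,
\begin{align*}
-\log\P(H(r))={}&\frac{e^2r^4}4-\frac{er^2}2\log(2\pi r^2)+\frac18\log^2(2\pi r^2)+\frac16\log r\\
&+\frac{13}{12}-\zeta'(-1)-2\log\mathcal E+\log\vartheta\Big(er^2-\frac12\log(2\pi r^2)\Big)+o(1).
\end{align*}
\end{thm}

Ghosh and Nishry also discovered that, on $H(r)$, the limiting density of zeros vanishes in the \emph{forbidden region} $r<|z|<\sqrt e\,r$. Our proof shows that the number of zeros in any compact part of the rescaled region is tight, and it identifies their limit.

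\begin{thm}\label{forbidden}
Let $\nu$ be the largest integer with $r^{2\nu}/\nu!\geq1$. Suppose that $r\to\infty$ along a sequence on which $r^{2\nu}/\nu!\to\tau\in[1,e]$. Conditionally on $H(r)$, the zeros of $g(rw)$ in the annulus $1<|w|<\sqrt e$ converge in distribution, in the vague topology, to the zeros of
$$
\sum_{j\in\mathbb Z}\frac{\xi_j\,w^j}{\sqrt{1+e^j/\tau}},
$$
where $(\xi_j)_{j\in\mathbb Z}$ are independent standard complex Gaussian variables.
\end{thm}

Up to an inversion, this limit is the permanental-determinantal point process of Katori and Shirai \cite{KS}.

For comparison, $n$ independent uniform points have covering radius of the larger order $(\log n/n)^{1/2}$, with Gumbel fluctuations \cite{J}. For the spherical ensemble, which is determinantal, the leading order of the largest hole was found in \cite{AZ}. On the line, Poisson limits for the largest gaps are known for unitary invariant random matrices \cite{FW,C} and for zeros of stationary Gaussian processes \cite{FM}. Peres and Vir\'ag \cite{PV} computed the hole probability of the power series with i.i.d.\ Gaussian coefficients exactly, using a determinantal structure that the GEF does not have.

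We prove Theorem \ref{main} by the scheme of \cite{FY}. One passes to an auxiliary process of isolated extremes, splits distant clusters, and evaluates each factor of a factorial moment in the universal local model. In \cite{FY} these steps rest on correlation functions of fixed order. Such functions do not detect a hole, so we need other inputs. The splitting comes from a coupling with independent GEFs (\S\ref{sec:sections}). The local analysis (\S\ref{sec:hole}) truncates $g$ just above degree $er^2$ and then uses the Schur--Cohn parameters of the resulting polynomial.

\bigskip
\emph{Notation.} Positive constants $c,C$ do not depend on $n$ or $r$ and may change at each occurrence. All estimates are for large $n$ or $r$. We set $q=1/e$.

\section{Gaussian holomorphic sections}\label{sec:sections}

In this section we recall two estimates for the Bergman kernel and use them to compare $Z_n$ with the zeros of the GEF.

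\subsection{The Bergman kernel}\label{sec:kernel}
The Gaussian section is $s=\sum_j\xi_js_j$, where $(s_j)$ is an orthonormal basis of $H^0(M,L^n)$ for the $L^2$ product with volume form $\omega$. Its covariance is the Bergman kernel $K_n$.

Around each point of $M$, take a normal coordinate $z$ and a preferred holomorphic frame of $L$, of squared norm $e^{-\phi}$. Then $\phi(z)=|z|^2+O(|z|^3)$ and $\omega=J\,dA$ with $J(z)=1+O(|z|)$. In the associated unit frame, uniformly in the base point,
\begin{equation}\label{near}
\frac\pi nK_n\Big(\frac u{\sqrt n},\frac v{\sqrt n}\Big)=e^{u\bar v-|u|^2/2-|v|^2/2}+O(n^{-2/5}),\qquad |u|,|v|\leq\log^2n .
\end{equation}
On all of $M\times M$ one has
\begin{equation}\label{far}
|K_n(z,w)|\leq Cn\,e^{-c\sqrt n\dist(z,w)}.
\end{equation}
See \cite{SZ,DLM,MM}, or the summary in \cite[\S2.2]{FY}.

From now on, \emph{distances on $M$ are multiplied by $\sqrt n$}, so that $M$ has area $\pi n$. The \emph{chart} at a point is the coordinate $u=\sqrt n\,z$. We write $\delta_n$ for the rescaled distance to $Z_n$, and we put $\ell=(\log n)^{3/2}$. The elementary estimate \eqref{ratio} below shows that $r_n^4\asymp\log n$.

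\subsection{Coupling with the GEF}
The events we study have probability close to $1/n$. We therefore need the zeros to be stable outside a much smaller event.

\begin{lem}\label{stable}
Fix $A,b>0$. With probability at least $1-e^{-Ar^4}$, the GEF has the following property. If $f$ is holomorphic near $B(3r)$ and $|f-g|\leq e^{-br^4}$ on $B(3r)$, then each zero of either function in $B(2r)$ is within $e^{-r/2}$ of a zero of the other.
\end{lem}

\begin{proof}
Let $K\geq3$ be a large constant. If $|g|<1$ on $B(Kr)$, Cauchy's estimate gives $|\xi_k|\leq K^{-k}$ for all $k\leq r^2$. This has probability at most $K^{-r^4/2}$. Also, $|\xi_k|\leq r^3+k$ for all $k$ with probability $1-O(e^{-r^6})$. So we may assume that $|g(z_0)|\geq1$ for some $z_0\in B(Kr)$, and that $|g|\leq e^{Cr^2}$ on $B(9Kr)$.

By Jensen's formula, $g$ has at most $Cr^2$ zeros in $z_0+B(4Kr)$. Divide $g$ by their Blaschke product for this disc. By Harnack's inequality, the quotient has modulus at least $e^{-Cr^2}$ on $z_0+B(2Kr)\supset B(3r)$. Hence
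$$
|g(z)|\geq e^{-Cr^2}\Big(\frac{e^{-r}}{8Kr}\Big)^{Cr^2}>e^{-br^4}\qquad\text{if }z\in B(3r),\ \delta_g(z)\geq e^{-r}.
$$
Thus the zeros of $f$ are within $e^{-r}$ of those of $g$. Conversely, each zero of $g$ in $B(2r)$ is the center of a circle of radius less than $e^{-r/2}$ on which $\delta_g\geq e^{-r}$. Rouch\'e's theorem applies on that circle.
\end{proof}

The next lemma replaces the splitting property of correlation functions. For the GEF itself, almost independence of this kind goes back to \cite{NSV}.

\begin{lem}\label{couple}
Fix $k$ and $A$. Let $\ell/20\leq R\leq3\ell$, and let $z_1,\dots,z_k\in M$ have mutual distances at least $10R$. One can couple $s$ with independent GEFs $g_1,\dots,g_k$ so that, with probability $1-O(n^{-A})$,
$$
\big|\min\{\delta_n(u),2r_n\}-\min\{\delta_{g_i}(u),2r_n\}\big|\leq e^{-r_n/3}
$$
for every $i$ and all $|u|\leq R$ in the chart at $z_i$.
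\end{lem}

\begin{proof}
Realize $s$ as the Bergman projection of a complex white noise with values in $L^n$. Restrict the noise to the disjoint discs $|v|\leq2R$ in the $k$ charts. After normalization, this gives independent white noises $W_i$ on $B(2R)$ with control measure $dA/\pi$. Extend them independently to $\C$, and define independent GEFs by
$$
g_i(u)=\int_\C e^{u\bar v-|v|^2/2}\,dW_i(v).
$$
Let $f_i$ represent $\sqrt{\pi/n}\,s$ in the chart and holomorphic frame at $z_i$. For $|u|\leq3R/2$, the variable $f_i(u)e^{-n\phi(u/\sqrt n)/2}$ equals
$$
\int_{B(2R)}\frac\pi nK_n\Big(\frac u{\sqrt n},\frac v{\sqrt n}\Big)J\Big(\frac v{\sqrt n}\Big)^{1/2}dW_i(v)
$$
plus a term of variance at most $Cne^{-cR}$, by \eqref{far}. So \eqref{near} gives
$$
\E|f_i(u)-g_i(u)|^2e^{-|u|^2}\leq n^{-3/4}.
$$
For holomorphic $F$, the quantity $|F(u)|^2e^{-|u|^2}$ is at most a constant times its integral over the unit disc around $u$. Taking high Gaussian moments, we get $|f_i-g_i|e^{-|u|^2/2}\leq n^{-1/3}$ on $B(1.4R)$ with probability $1-O(n^{-A})$.

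The maps $T_aF(u)=F(u+a)e^{-u\bar a-|a|^2/2}$ preserve the law of the GEF. For $|a|\leq1.2R$ we have
$$
|T_af_i-T_ag_i|\leq n^{-1/3}e^{9r_n^2/2}\leq e^{-cr_n^4}\quad\text{on }B(3r_n).
$$
Apply Lemma \ref{stable} for each $a$ in an $r_n$-net of $B(1.2R)$. This proves the claim, because geodesic and Euclidean distances in $B(2R)$ differ by $O(n^{-1/3})$.
\end{proof}

\section{The hole event}\label{sec:hole}

This section deals with the GEF only. We prove Theorems \ref{hole} and \ref{forbidden}, and then describe the zeros around a hole. Put
$$
\sigma_k=\frac{r^k}{\sqrt{k!}},\qquad h=\frac1{e^2r^3},\qquad N=\lfloor er^2\rfloor,\qquad \eta=N^{-3}.
$$
We sometimes change $r$ by $O(h)$ while keeping $N$ fixed. This is harmless, since our estimates use only $|N-er^2|\leq2$.

The sequence $\sigma_k$ is log-concave, and Stirling's formula gives
\begin{equation}\label{sigma}
\sigma_{N+j}^2\leq2^{-j}\quad(j\geq0),\qquad \log\sigma_{N+j}^2=-j+O(\log N)\quad(|j|\leq\sqrt N).
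\end{equation}
It follows that $\prod_{k=1}^N\sigma_k^{-2}\leq e^{C\log^2N}\Pi(r)$, and that
$$
-(\log\Pi)'(r)=\frac2r\sum_k\frac{k\sigma_k^2}{1+\sigma_k^2}\sim e^2r^3.
$$
Hence, locally uniformly in $x$,
\begin{equation}\label{ratio}
\log\Pi(r)\sim-e^2r^4/4,\qquad \Pi(r+xh)\sim e^{-x}\Pi(r).
\end{equation}

We call an event \emph{negligible} if its probability is $o(\Pi(r))$. Outside a negligible event, $|\xi_k|\leq k^2$ for all $k\geq N$, and therefore
\begin{equation}\label{tail}
\sum_{k>N+m}|\xi_k|\sigma_k\leq e^{-m/4}\qquad\text{for all }m\geq N^{1/100}.
\end{equation}

\subsection{Polynomials without zeros in the disc}
Let $g_d$ be the Taylor polynomial of $g$ of degree $d$, and let $H_d(r)$ be the event that $g_d$ has no zero in $B(r)$. Write
$$
t=|\xi_0|^2,\qquad P(w)=\frac{g_d(rw)}{\xi_0}=1+\sum_{k=1}^dc_kw^k=\prod_{i=1}^d(1-\zeta_iw).
$$
Then $H_d(r)$ says that all $|\zeta_i|<1$. The joint density of $(t,c_1,\dots,c_d)$ is
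\begin{equation}\label{density}
\pi^{-d}\Big(\prod_{k=1}^d\sigma_k^{-2}\Big)t^de^{-t(1+Y)},\qquad Y=\sum_{k=1}^d\frac{|c_k|^2}{\sigma_k^2}.
\end{equation}
We use two sets of coordinates on $H_d(r)$.

The first consists of the $\zeta_i$. In these coordinates, Lebesgue measure has density $\prod_{i<j}|\zeta_i-\zeta_j|^2/d!$. Let $W$ be a positive continuous function on $[0,1]$, and put $\mu_k=\int_0^1x^{k-1}W(x)\,dx$. Orthogonality of monomials gives
\begin{equation}\label{partition}
\pi^{-d}\int_{H_d(r)}\prod_iW(|\zeta_i|^2)\,dc=\mu_1\cdots\mu_d .
\end{equation}
Let $\P_W$ be the probability measure proportional to this integrand. Each Schur polynomial $s_\lambda$ is an alternant divided by the Vandermonde determinant. So the $s_\lambda(\zeta)$ are orthogonal under $\P_W$, and for $\lambda$ with at most $d$ parts,
\begin{equation}\label{schur}
\E_W|s_\lambda(\zeta)|^2=\prod_{i=1}^d\frac{\mu_{\lambda_i+d-i+1}}{\mu_{d-i+1}}\leq1.
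\end{equation}
For a positive integer $p$, expand $P(w)^{-p}$ and $P(w)^p$ by the Cauchy identity and its dual \cite[I.4]{Mac}. With $w$ repeated $p$ times, \eqref{schur} gives
\begin{equation}\label{moments}
\E_W|P(w)|^{\pm2p}\leq\sum_\lambda|s_\lambda(w,\dots,w)|^2=(1-|w|^2)^{-p^2},\qquad|w|<1 .
\end{equation}

The second set of coordinates comes from the Schur--Cohn recursion
\begin{equation}\label{szego}
P_k=P_{k-1}+\alpha_kw\Phi_{k-1},\qquad \Phi_k=w\Phi_{k-1}+\bar\alpha_kP_{k-1},\qquad P_0=\Phi_0=1 .
\end{equation}
Here $\Phi_k(w)=w^k\overline{P_k(1/\bar w)}$. By the Schur--Cohn criterion, $(\alpha_1,\dots,\alpha_d)\mapsto P_d$ is a bijection from the open unit polydisc onto the polynomials of degree at most $d$ with constant term $1$ and no zero in $B(1)$.

At step $k$, the new top coefficient is $\alpha_k$. The other $k-1$ coefficients undergo a real linear map of determinant $(1-|\alpha_k|^2)^{k-1}$. So if $P$ is uniform among these polynomials, the $\alpha_k$ are independent with densities $\frac k\pi(1-|\alpha|^2)^{k-1}$. This description is known; see \cite{Fam}, and \cite{ZS,KK} for its relation to truncated unitary matrices.

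Let $\P_0$ be the law under which $P$ is uniform and $t$ is an independent Gamma variable of shape $d+1$. By \eqref{density} and \eqref{partition} with $W=1$, every event $G$ defined by $(t,P)$ satisfies
\begin{equation}\label{exact}
\P(H_d(r)\cap G)=\Big(\prod_{k=1}^d\sigma_k^{-2}\Big)\,\E_0\big[e^{-tY}1_G\big].
\end{equation}

\subsection{Truncation}
To discard the tail of $g$ on the hole event, we need a lower bound for the modulus. The following bound improves as the degree decreases, so it can be iterated. The use of circular means in its proof is in the spirit of \cite{ZZ,GN}.

\begin{lem}\label{modulus}
Let $N^{1/100}\leq m\leq N^2$ and $d=N+m$. Outside an event of probability at most $e^{-m}\Pi(r)$, the event $H_d(r)$ implies
$$
\big|\log|g_d|\big|\leq m^{2/3}\qquad\text{on }B((1-\eta)r).
$$
\end{lem}

\begin{proof}
For $N<j\leq d$ put $x_j=r^2/j$. The sequence $\sigma_k^2x_j^{-k}=j^k/k!$ is largest at $k=j$. Parseval's identity and Jensen's formula on the circle $|w|^2=1/x_j$ then give
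$$
1+Y\geq\sigma_j^{-2}x_j^{\,j}\sum_{k=0}^d|c_k|^2x_j^{-k}\geq\sigma_j^{-2}x_j^{\,j}\prod_i\max\{1,|\zeta_i|^2/x_j\}.
$$
Multiply these $m$ inequalities, and use
$$
e^{-t(1+Y)}\leq e^{-t(1-1/N)}e^{-t(1+Y)/N}\leq e^{-t(1-1/N)}\frac{m!\,N^m}{t^m(1+Y)^m}.
$$
With $W(x)=\prod_{j=N+1}^d\min\{1,x_j/x\}$, we find that the density \eqref{density} is at most
\begin{equation}\label{majorant}
m!\,N^m\Big(\prod_{k=1}^N\sigma_k^{-2}\Big)\Big(\prod_jx_j^{-j}\Big)\;t^Ne^{-t(1-1/N)}\;\pi^{-d}\prod_iW(|\zeta_i|^2).
\end{equation}

Put $\Lambda_k=x_dx_{d-1}\cdots x_{d-k+1}$, so that $W(x)\leq\Lambda_kx^{-k}$ for $0\leq k\leq m$. Then $\mu_k\leq\Lambda_{k-1}\leq d\Lambda_k$ for $k\leq m$, and $\mu_k\leq\Lambda_m/(k-m)$ for $k>m$. Therefore
$$
\mu_1\cdots\mu_d\leq\frac{d^m}{N!}\,\Lambda_1\cdots\Lambda_m\,\Lambda_m^N=\frac{d^m}{N!}\prod_jx_j^{\,j}.
$$
By \eqref{partition}, the mass of \eqref{majorant} on $H_d(r)$ is at most $e^{Cm\log N}\Pi(r)$. After normalization, $P$ has law $\P_W$, and $t$ is a Gamma variable of shape $N+1$ and rate $1-1/N$.

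Let $a=m^{2/3}$. Under the normalized law, $|\log t|>a$ has probability at most $2e^{-m^{7/6}}$, because $(N+1)a\geq m^{7/6}$. For $|w|=1-\eta$, the bound \eqref{moments} with $p=\lfloor\sqrt m\rfloor$ gives
$$
\P_W\big(\big|\log|P(w)|\big|>a/3\big)\leq2e^{-2pa/3}\eta^{-p^2}\leq e^{-m^{7/6}/2}.
$$
On this circle $|P'/P|\leq d/\eta$. So a net of $N^6$ points determines $\log|P|$ there to within $1$, and the maximum principle extends the bound to the disc. The exceptional event thus has probability at most $CN^6e^{-m^{7/6}/2+Cm\log N}\Pi(r)\leq e^{-m}\Pi(r)$.
\end{proof}

\subsection{Proof of Theorem \ref{hole}}
For the rest of the section, we fix
$$
m=\lceil N^{1/100}\rceil,\qquad d=N+m,\qquad d_0=N-m.
$$

\begin{lem}\label{poly}
We have $\P(H_d(r))=(\kappa+o(1))\Pi(r)$. Outside a negligible event, $H_d(r)$ implies
\begin{equation}\label{small}
|\xi_0|^2\leq2N,\qquad\sum_{k=1}^d|\xi_k|^2\leq\sqrt N .
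\end{equation}
\end{lem}

We first deduce the first formula of Theorem \ref{hole} from this lemma. All implications in this paragraph hold outside negligible events. Put $m_0=N^2$ and $m_{j+1}=\max\{\lceil m_j^{3/4}\rceil,m\}$, so that $m_{20}=m$. On $B(3r)$ we have $|g-g_{N+m_0}|\leq e^{-N^2}$. So by Lemma \ref{stable}, $H(r)$ implies $H_{N+m_0}((1-\eta)r)$. Since $m_{j+1}/4>m_j^{2/3}$, Lemma \ref{modulus} and \eqref{tail} show that
$$
H_{N+m_j}\big((1-\eta)^{j+1}r\big)\quad\text{implies}\quad H_{N+m_{j+1}}\big((1-\eta)^{j+2}r\big).
$$
Hence $H(r)$ implies $H_d((1-\eta)^{21}r)$. The same two estimates show that $H_d(r/(1-\eta))$ implies $H(r)$.

These two polynomial events are nested, and $H_d(r)$ lies between them. By Lemma \ref{poly} and \eqref{ratio}, both have probability $(\kappa+o(1))\Pi(r)$, because $\eta r=o(h)$. We conclude that
\begin{equation}\label{same}
\P(H(r))=(\kappa+o(1))\Pi(r),\qquad H(r)\,\triangle\,H_d(r)\text{ is negligible}.
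\end{equation}

\begin{proof}[Proof of Lemma \ref{poly}]
Let $D$ be the diagonal matrix with entries $D_i=\sigma_{d-i}^{-2}$, $0\leq i<2m$. By \eqref{sigma} and log-concavity, $\sigma_k^2\geq cN^3$ for $3\leq k\leq d_0$. Thus $\sum_{k=1}^{d_0}\sigma_k^{-2}$ and $\sum_{k>d}\sigma_k^2$ tend to zero, and \eqref{exact} becomes
\begin{equation}\label{exact2}
\frac{\P(H_d(r)\cap G)}{\Pi(r)}=(1+o(1))\det(I+D)\,\E_0\big[e^{-tY}1_G\big].
\end{equation}
Here $\det(I+D)\leq e^{Cm^2}$. So we may ignore any contribution of size $O(e^{-cN^{1/10}})$ to the expectation. Since $tY=\sum_{k=1}^d|\xi_k|^2$, this already proves \eqref{small}.

For the same reason we may assume that $|t-N|\leq N^{3/5}$, and that the vector
$$
\beta=(\sqrt t\,\bar\alpha_{d-i})_{0\leq i<2m}
$$
lies in the polydisc $Q=\{\max_i|\beta_i|\leq N^{1/20}\}$. Given such a $t$, the density of $\beta$ on $Q$ is $(1+o(1))\pi^{-2m}e^{-|\beta|^2}$, uniformly. Split $Y=Y_-+Y_+$, where $Y_-$ contains the terms with $k\leq d_0$.

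\emph{Step 1: the top coefficients.} Condition on $t$ and $P_{d_0}$. Put $u=\Phi_d/P_{d_0}$ and $v=P_d/P_{d_0}$. The pair $(u,v)$ is obtained from $(\Phi_{d_0}/P_{d_0},1)$ by the last $2m$ steps of \eqref{szego}, and $|\Phi_{d_0}/P_{d_0}|\leq1$ on $B(1)$. Expand these steps in $\alpha_k,\bar\alpha_k$. Each subset of the $2m$ indices contributes one monomial to $u$ and one to $v$, with a holomorphic coefficient bounded by $1$ on $B(1)$. On $Q$ we have $m|\alpha_k|=O(N^{-0.44})$. Hence, on $B(1)$,
\begin{equation}\label{uv}
v=1+O(N^{-0.44}),\qquad u=w^{2m}\frac{\Phi_{d_0}}{P_{d_0}}+\sum_{i<2m}\bar\alpha_{d-i}w^i+O(N^{-0.88}).
\end{equation}
The first derivatives of the last error term in $\alpha_k,\bar\alpha_k$ are $O(N^{-0.44})$.

Let $U\in\C^{2m}$ consist of the first $2m$ Taylor coefficients of $\sqrt t\,u$. The entries of $U-\beta$ are $O(N^{-0.38})$, and their derivatives in $\beta,\bar\beta$ are $O(N^{-0.44})$. So $\beta\mapsto U$ is injective on $Q$, its image contains $Q/2$, and its Jacobian is $1+o(1)$. Moreover, $|U|^2=|\beta|^2+o(1)$. This is a quantitative form of the Gaussian limit found by Krishnapur \cite{Kr}.

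Write $P_{d_0}=\sum_ka_kw^k$, and let $T=(a_{i-j})_{0\leq i,j<2m}$. This matrix is lower triangular with unit diagonal. The identity $\Phi_d=P_{d_0}u$ says that $\sqrt t\,\bar c_{d-i}=(TU)_i$. Thus $tY_+=U^*T^*DTU$ exactly, and Gaussian integration gives
\begin{equation}\label{gauss}
\E_0\big[e^{-tY_+}1_Q\,\big|\,t,P_{d_0}\big]=\frac{1+o(1)}{\det(I+T^*DT)}+O(e^{-cN^{1/10}}).
\end{equation}
The errors are uniform in $P_{d_0}$.

\emph{Step 2: the low coefficients.} Under $\P_0$, the reciprocal roots of $P_{d_0}$ have law $\P_W$ with $W=1$ and degree $d_0$. Let $p_j$ be their power sums. For fixed $\lambda$, the norm in \eqref{schur} tends to $1$. The argument of Diaconis and Shahshahani \cite{DS}, which expands products of power sums in Schur polynomials, now shows that the mixed moments of $(p_j/\sqrt j)_{j\geq1}$ converge to those of independent standard complex Gaussians $(X_j)_{j\geq1}$.

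Also, $p_j$ is a signed sum of $j$ Schur polynomials, and $\pm a_k$ is a single one. So \eqref{schur} gives
\begin{equation}\label{second}
\E_0|p_j|^2\leq j,\qquad\E_0|a_k|^2\leq1 .
\end{equation}
By \eqref{uv} we have $c_1=-p_1+o(1)$, $|c_2|\leq C(1+|a_1|+|a_2|)$ and $\sum|c_k|^2\leq2\sum|a_k|^2$. Recall that $t/\sigma_1^2\to e$, that $\sigma_2^2\geq cN^2$, and that $\sigma_k^2\geq cN^3$ for $3\leq k\leq d_0$. With \eqref{second}, this yields
\begin{equation}\label{low}
\sup_{\beta\in Q}\big|tY_--e|p_1|^2\big|\to0\quad\text{in $\P_0$-probability}.
\end{equation}

\emph{Step 3: the determinant.} Put $\Delta=\det(I+T^*DT)/\det(I+D)$. By the Cauchy--Binet formula,
$$
\det(I+T^*DT)=\sum_{|S|=|S'|}\Big(\prod_{i\in S}D_i\Big)|\det T_{S,S'}|^2 .
$$
The terms with $S'=S$ show that $\Delta\geq1$.

A set $S$ of size $k$ has the form $\{\lambda_i+k-i\}_{i\leq k}$, for a partition $\lambda$ in the $k\times(2m-k)$ box. Let $\mu$ correspond to $S'$. By the Jacobi--Trudi formula, $\det T_{S,S'}$ is the skew Schur function $s_{\lambda/\mu}$, specialized so that the complete symmetric functions equal the $a_k$. The power sums of this specialization are $-p_j$. Since $D_{i+1}/D_i=q(1+O(m/N))$ and $|\lambda|\leq m^2$, we obtain
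$$
\det(I+T^*DT)=(1+o(1))\sum_{k=0}^{2m}D_0\cdots D_{k-1}\sum_{\lambda\subset k\times(2m-k)}q^{|\lambda|}\sum_\mu|s_{\lambda/\mu}|^2 .
$$
By \eqref{sigma}, the weights $D_0\cdots D_{k-1}$ concentrate on $k=m+O(\log N)$. For such $k$, the box contains any fixed partition. In particular, the case $T=I$ gives
\begin{equation}\label{detD}
\det(I+D)=(1+o(1))\,\mathcal E^{-1}\sum_{k=0}^{2m}D_0\cdots D_{k-1}.
\end{equation}

We now use the identity \cite[I.5, Example 28]{Mac}, which also gives the partition function of the periodic Schur process \cite{Bor}:
\begin{equation}\label{mac}
\mathcal E\sum_{\lambda,\mu}q^{|\lambda|}|s_{\lambda/\mu}|^2=\exp\Big(\sum_{j\geq1}\frac{q^j}{1-q^j}\frac{|p_j|^2}j\Big).
\end{equation}
Up to factors $1+o(1)$, the ratio $\Delta$ is bounded above by \eqref{mac}, and below by any fixed partial sum of its left side. Step 2 gives the limits of both bounds, with \eqref{second} controlling the tail in $j$. Consequently
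$$
(p_1,\Delta)\ \Rightarrow\ \Big(X_1,\ \exp\sum_{j\geq1}\frac{q^j|X_j|^2}{1-q^j}\Big).
$$

Finally, combine \eqref{exact2}, \eqref{gauss} and \eqref{low}. Since $\Delta\geq1$, bounded convergence gives
$$
\frac{\P(H_d(r))}{\Pi(r)}=\E_0\Big[\frac{e^{-e|p_1|^2}}{\Delta}\Big]+o(1)\to\Big(\frac1{1-q}+e\Big)^{-1}\prod_{j\geq2}(1-q^j)=\frac{\mathcal E}e .\qedhere
$$
\end{proof}

It remains to expand $\Pi(r)$. As noted before \eqref{exact2}, $\Pi(r)^{-1}\sim\det(I+D)\prod_{k\leq d}\sigma_k^2$. So \eqref{detD} gives
$$
\frac1{\Pi(r)}\sim\frac1{\mathcal E}\sum_{j=d_0+1}^{d+1}\frac{r^{j(j-1)}}{1!\,2!\cdots(j-1)!}.
$$
Barnes' formula states that
$$
\log\prod_{k<j}k!=\frac{j^2}2\log j-\frac34j^2+\frac j2\log2\pi-\frac1{12}\log j+\zeta'(-1)+o(1).
$$
Put $x=er^2$ and $y=\frac12\log(2\pi r^2)$. Uniformly for $|j-x|\leq m+3$, the logarithm of the $j$-th summand is
$$
\frac{x^2}4-xy+\frac{y^2}2+\frac1{12}\log x-\zeta'(-1)-\frac{(j-x+y)^2}2+o(1).
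$$
Summing over $j$ and subtracting $\log\kappa=\log\mathcal E-1$ completes the proof of Theorem \ref{hole}.

\subsection{Proof of Theorem \ref{forbidden}}
By \eqref{same}, we may condition on $H_d(r)$ instead of $H(r)$. The proof of Lemma \ref{poly} describes this conditional law up to $o(1)$ in total variation. The polynomial $P_{d_0}$ has a density proportional to $e^{-e|p_1|^2}/\Delta$ with respect to $\P_0$, and this density is bounded. Given $P_{d_0}$, the vector $U$ is complex Gaussian with covariance $(I+T^*DT)^{-1}$.

By \eqref{second}, $\log P_{d_0}$ is tight as a holomorphic function on the open unit disc. So it suffices to prove the theorem conditionally on a deterministic sequence of polynomials $P_{d_0}$ that converges locally uniformly to some $P_\infty=\exp\sum_{j\geq1}b_jz^j$.

Let $z=1/\bar w$, so that $\sqrt q<|z|<1$. Put
$$
i_0=d-\nu=m+O(\log N),\qquad F_r(z)=\sum_{i<2m}U_iz^{i-i_0}.
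$$
We have $g_d(rw)=\xi_0w^d\,\overline{P_{d_0}(z)u(z)}$. Since $|u|\leq2$ on $B(1)$, the function $\sqrt t\,z^{-i_0}u-F_r$ tends to zero locally uniformly. So does $w^{-\nu}(g-g_d)(rw)$ outside a negligible event, because $\sigma_{N+j}^2\leq Cq^j$ for $j\geq0$. Hence, locally uniformly in the annulus,
\begin{equation}\label{annulus}
w^{-\nu}g(rw)=\frac{\xi_0}{|\xi_0|}\,\overline{P_{d_0}(z)F_r(z)}+o(1).
\end{equation}

Let $\|\cdot\|_\rho$ be the normalized $L^2$ norm on $|z|=\rho$. The Hardy space of the annulus has the equivalent norm
\begin{equation}\label{norm}
\|F\|^2=\|F\|_1^2+\tau^{-1}\|P_\infty F\|_{\sqrt q}^2 .
\end{equation}
We have $D_{i_0+j}=(1+o(1))\tau^{-1}q^j$ uniformly. The vector $TU$ lists the Laurent coefficients of $P_{d_0}F_r$ of degree less than $2m-i_0$. The remaining terms have $\|\cdot\|_{\sqrt q}$-norm at most
$$
(\sqrt q/0.9)^{2m-i_0}\|P_{d_0}F_r\|_{0.9}=o(\|F_r\|).
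$$
Thus $U^*(I+T^*DT)U=(1+o(1))\|F_r\|^2$, uniformly in $U$. Laurent polynomials are dense in the Hardy space. So the covariance of $F_r$ converges locally uniformly to the reproducing kernel of \eqref{norm}, and $F_r$ converges in distribution to the Gaussian analytic function $F_\infty$ with that kernel.

Finally, set
$$
\psi(z)=\sum_{j\geq1}\frac{q^j}{1-q^j}\big(\bar b_jz^{-j}-b_jz^j\big),\qquad q<|z|<1/q.
$$
Then $|e^\psi|=1$ on $|z|=1$, and $|e^\psi|=|P_\infty|$ on $|z|=\sqrt q$. Multiplication by $e^\psi$ therefore carries \eqref{norm} to the norm in which the $z^j$ are orthogonal with squared norms $1+q^j/\tau$. Hence $e^\psi F_\infty$ has the law of $\sum_j\xi_jz^j(1+q^j/\tau)^{-1/2}$. The theorem follows from \eqref{annulus} and Hurwitz's theorem.

\subsection{Zeros around the hole}
Moving the boundary of the hole by $O(h)$ changes its probability by a bounded factor. We compute this factor.

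\begin{lem}\label{deform}
Let $\gamma$ be a continuous real function on the circle, with mean $\gamma_0$. Then
$$
\P\big(g\text{ has no zero in }\{|z|\leq r+h\gamma(\arg z)\}\big)=(e^{-\gamma_0}+o(1))\,\P(H(r)).
$$
\end{lem}

\begin{proof}
By \eqref{ratio} and \eqref{same}, we may add a constant to $\gamma$. By monotonicity and uniform approximation, we may then assume that $\gamma$ is a strictly positive trigonometric polynomial. Let $\psi$ be the polynomial with $\psi(0)=\gamma_0$ and real part $\gamma$ on the unit circle. Put
$$
\varphi(z)=z\big(1+N^{-2}\psi(z/r)\big).
$$
For each $\epsilon>0$ and large $r$, the set $\varphi(B(r))$ lies between the domains defined by $\gamma-\epsilon$ and $\gamma+\epsilon$. So it is enough to treat the event $H^\varphi\subset H(r)$ that $\tilde g=g\circ\varphi$ has no zero in $B(r)$.

Let $\xi=(\xi_0,\dots,\xi_d)$. The corresponding coefficients of $\tilde g$ form a vector $A\xi$. The matrix $A$ is lower triangular, and $A_{k+j,k}$ is $\sigma_k/\sigma_{k+j}$ times the coefficient of $w^j$ in $(1+N^{-2}\psi(w))^k$. For $k+j\leq d$ we have $\sigma_k/\sigma_{k+j}\leq2^j$. Hence
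\begin{gather*}
\|A-I\|\leq(1+CN^{-2})^d-1=O(1/N),\\
|\det A|^2=(1+\gamma_0N^{-2})^{d(d+1)}\to e^{\gamma_0}.
\end{gather*}
Moreover, $A$ fixes the zeroth coordinate and does not mix it with the others. A change of variables therefore gives
\begin{equation}\label{quasi}
\P(A\xi\in S)=(e^{-\gamma_0}+o(1))\,\P(\xi\in S),
\end{equation}
uniformly over Borel sets $S\subset\{x\in\C^{d+1}:\sum_{k\geq1}|x_k|^2\leq2\sqrt N\}$.

Let $\tilde g_d$ be the Taylor polynomial of $\tilde g$ of degree $d$. Suppose that $\sum_{k=1}^d|\xi_k|^2\leq2\sqrt N$, and that $|\xi_k|\leq k^2$ for $k>d$. The same coefficient estimate shows that on $B(r)$,
\begin{equation}\label{tail2}
|\tilde g-\tilde g_d|\leq C\sigma_d\sum_{k=1}^d|\xi_k|+\sum_{k>d}k^2\sigma_k(1+CN^{-2})^k\leq e^{-m/5}.
\end{equation}

Put $a=m^{2/3}$. For the lower bound, let $S$ be the set of $\xi$ for which \eqref{small} holds and $|g_d|\geq e^{-a}$ on $B(r)$. By Lemmas \ref{modulus} and \ref{poly} at radius $r/(1-\eta)$, we have $\P(\xi\in S)\geq(1-o(1))\P(H(r))$. By \eqref{tail2}, the event $A\xi\in S$ implies $H^\varphi$ outside a negligible event. Now apply \eqref{quasi}.

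For the upper bound, we work on $H^\varphi$ and discard negligible events. By \eqref{same}, both \eqref{small} and the conclusion of Lemma \ref{modulus} hold. Thus $|g|\geq e^{-a}/2$ on $B((1-\eta)r)$. Also $|g|\leq2e^a$ on $\varphi(B(r))$, because the maximum modulus of $g_d$ grows by a factor at most $(1+CN^{-2})^d$ between these two sets.

The function $\log(2e^a/|\tilde g|)$ is therefore nonnegative and harmonic in $B(r)$, and it is at most $3a$ on $|z|=r-Ch$. By Harnack's inequality along radii, it is at most $C_\epsilon a$ on $B(r-\epsilon h)$. So by \eqref{tail2}, $\tilde g_d$ has no zero in $B(r-\epsilon h)$. Now \eqref{quasi} and Lemma \ref{poly} give $\P(H^\varphi)\leq(e^{\epsilon-\gamma_0}+o(1))\P(H(r))$. Let $\epsilon\to0$.
\end{proof}

We also need to know that one hole does not create a second one further away.

\begin{lem}\label{nosecond}
Conditionally on $H(r)$, with probability tending to one, $\delta_g(z)\leq r/5$ whenever $1.9r\leq|z|\leq r^7$.
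\end{lem}

\begin{proof}
We use Offord's argument in the form given in \cite{S}. By \eqref{same} and Lemma \ref{poly}, we may condition on values of $\xi_0,\dots,\xi_d$ satisfying \eqref{small}, and leave the other coefficients free. Since $1.8^2>e$, we have
$$
e^{-|z|^2}\sum_{k\leq d}|z|^{2k}/k!\leq e^{-cr^2}\qquad\text{for }|z|\geq1.8r.
$$
For such $z$, the Gaussian variable $g^*(z)=g(z)e^{-|z|^2/2}$ has mean of modulus at most $1$ and variance in $[1/2,1]$. Hence $\E\exp|\log|g^*(z)||\leq C$.

Take a disc of radius $r/10$ in $\{|z|\geq1.8r\}$. Let $\chi\geq0$ be a fixed smooth bump function, rescaled to this disc, and let $\nabla^2$ denote the Laplacian. If the disc contains no zero, then
$$
\int\nabla^2\chi\,\log|g^*|\,dA=-2\int\chi\,dA\leq-cr^2 .
$$
Since $\int|\nabla^2\chi|\,dA$ is a constant, the inequalities of Jensen and Markov bound the probability of this event by $Ce^{-cr^2}$. A union bound over an $(r/10)$-net of the annulus finishes the proof.
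\end{proof}

\section{Proof of Theorem \ref{main}}

Throughout this section, $r=r_n$ and $h=1/(e^2r^3)$. Fix $x_0\in\mathbb R$, and put
$$
\rho=r+(x_0-1)h,\qquad E_z=\{\delta_n(z)>\rho\}\quad(z\in M).
$$
By \eqref{defrn}, \eqref{ratio} and Theorem \ref{hole},
\begin{equation}\label{prho}
\P(H(\rho))=(1+o(1))\,4e^{1-x_0}h^2/n .
\end{equation}
We write $B(z,a)$ for the open geodesic disc of radius $a$ around $z$.

We begin with the local model, which accounts for the factor $1/4$ in \eqref{defrn}. Let $(\theta_j,y_j)$ be a Poisson process on $[0,2\pi)\times(0,\infty)$ with intensity $d\theta\,dy/2\pi$. Set
$$
\Gamma(v)=\min_j\big(y_j-\langle v,e^{i\theta_j}\rangle\big),\qquad v\in\C=\mathbb R^2 .
$$

\begin{lem}\label{apex}
Almost surely, $\Gamma$ has a unique maximizer $v_*$. Exactly three of the affine functions are active there, and $0$ is interior to the triangle formed by their gradients. On the set $\{y>|v|\}$, the pair $(v_*,\Gamma(v_*))$ has density $e^{-y}/(4\pi)$.
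\end{lem}

\begin{proof}
The function $\Gamma$ is concave, is locally a finite minimum, and tends to $-\infty$ at infinity. At a maximizer, $0$ is a convex combination of the active gradients. Almost surely, no two directions are equal or opposite, and no four of the planes meet. The first two claims follow.

For the density, apply the Mecke formula to the active triple, and substitute $y_i=y+\langle v,e^{i\theta_i}\rangle$. The Jacobian is twice the area of the triangle with vertices $e^{i\theta_i}$. For $y>|v|$, the probability that no other plane passes below $(v,y)$ is $e^{-y}$. The area of the triangle is half the sum of the sines of its three arcs. For independent uniform angles, its expectation on the event that the triangle contains $0$ is therefore
$$
\frac32\cdot\frac1{2\pi^2}\int_0^\pi a\sin a\,da=\frac3{4\pi}.
$$
The density is $\frac2{3!}\cdot\frac3{4\pi}e^{-y}$.
\end{proof}

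The next lemma describes $\delta_n$ near points where it is large. We prove it at the end of the section.

\begin{lem}\label{local}
Fix $k$. The following statements hold uniformly in $z_1,\dots,z_k\in M$.
\begin{enumerate}
\item If the mutual distances are at least $\ell/2$, then $\P(\bigcap_iE_{z_i})\sim\P(H(\rho))^k$.
\item Suppose that they are at least $30\ell$, and condition on $\bigcap_iE_{z_i}$. With probability tending to one, each $B(z_i,2\ell)$ contains exactly one local maximum of $\delta_n$ with value above $\rho$. If $u_i$ is its position in the chart at $z_i$, then the pairs
$$
\big(u_i/h,\ (\delta_n(u_i)-\rho)/h\big),\qquad 1\leq i\leq k,
$$
converge in distribution to independent copies of $(v_*,\Gamma(v_*))$.
\end{enumerate}
\end{lem}

\subsection{An auxiliary point process}
Let $\mathcal X_n$ be the set of local maxima of $\delta_n$ with value above $r+x_0h$. As in \cite[\S4.1]{FY}, we keep only the isolated ones:
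$$
\widetilde{\mathcal X}_n=\{w\in\mathcal X_n:\ \mathcal X_n\cap B(w,\ell)=\{w\}\}.
$$

\begin{lem}\label{isolated}
We have $\P(\widetilde{\mathcal X}_n\neq\mathcal X_n)\to0$.
\end{lem}

\begin{proof}
Suppose that $w\in\mathcal X_n\setminus\widetilde{\mathcal X}_n$, and let $z\in B(w,h)$. Then $E_z$ holds, because $\delta_n$ is $1$-Lipschitz. Moreover, $B(z,2\ell)$ contains two local maxima with values above $\rho$. So the set of points $z$ with these two properties has area at least $ch^2$.

By Lemma \ref{local} and \eqref{prho}, the expected area of this set is $\pi n\cdot o(h^2/n)=o(h^2)$. Markov's inequality gives the claim.
\end{proof}

\subsection{Factorial moments}
Let $f:[x_0,\infty]\times M\to[0,1]$ be continuous. Put
$$
f_w=f\big((\delta_n(w)-r)/h,\,w\big),\qquad I(z)=\int_{x_0}^\infty f(x,z)e^{-x}dx.
$$
We claim that for every $k\geq1$,
\begin{equation}\label{factorial}
\E\sum_{\substack{w_1,\dots,w_k\in\widetilde{\mathcal X}_n\\ \text{distinct}}}f_{w_1}\cdots f_{w_k}\ \longrightarrow\ \Big(\int_MI\,\frac\omega\pi\Big)^k .
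\end{equation}

Each disc $B(w,h)$ has area $(1+o(1))\pi h^2$, and distinct points of $\widetilde{\mathcal X}_n$ are at least $\ell$ apart. So the left side of \eqref{factorial} equals
\begin{equation}\label{integral}
\frac{1+o(1)}{(\pi h^2)^k}\int\E\prod_{i=1}^k\Big(\sum_{w\in\widetilde{\mathcal X}_n\cap B(z_i,h)}f_w\Big)\,dz_1\cdots dz_k .
\end{equation}
Here $dz=n\omega$, and the integral is over tuples with mutual distances at least $\ell/2$.

The $i$-th inner sum has at most one term, and it is bounded by $1_{E_{z_i}}$. By Lemma \ref{local}(1) and \eqref{prho}, the integrand is $O((h^2/n)^k)$. The tuples with some distance below $30\ell$ have volume $o(n^k)$, so they contribute $o(1)$.

For the other tuples, Lemmas \ref{apex} and \ref{local}(2) show that the integrand is
\begin{align*}
&\P(H(\rho))^k\Big(\prod_{i=1}^k\frac14\int_1^\infty f(x_0-1+y,z_i)e^{-y}dy+o(1)\Big)\\
&\hspace{4cm}=\Big(\frac{h^2}n\Big)^k\Big(\prod_{i=1}^kI(z_i)+o(1)\Big).
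\end{align*}
Substituting this in \eqref{integral} proves \eqref{factorial}.

By the Bonferroni inequalities and Lemma \ref{isolated},
$$
\E\prod_{w\in\mathcal X_n}(1-f_w)\to\exp\Big(-\int_MI\,\frac\omega\pi\Big).
$$
Since $f$ and $x_0$ are arbitrary, Theorem \ref{main} follows.

The same argument proves Theorem \ref{maingef}. One replaces $M$ by $B(R)$, which has area $\pi n$, and uses the maps $T_a$ as charts. The analogue of \eqref{near} is then an identity, and it implies the analogue of \eqref{far}. Points $z_i$ within distance $h$ of the boundary contribute $o(1)$ to \eqref{integral}. Only Lemma \ref{local} is left to prove.

\begin{proof}[Proof of Lemma \ref{local}]
It suffices to consider an arbitrary sequence of tuples. Apply Lemma \ref{couple} with $A=k+1$, taking $R=\ell/20$ for (1) and $R=3\ell$ for (2). Outside an event of probability $O(n^{-k-1})$, each $E_{z_i}$ lies between the hole events of $g_i$ with radii $\rho\pm e^{-r/3}$. By \eqref{ratio} and Theorem \ref{hole}, both have probability $(1+o(1))\P(H(\rho))$. This proves (1).

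It also shows that conditioning on $\bigcap_iE_{z_i}$ is the same, up to $o(1)$ in total variation, as conditioning each $g_i$ on $H(\rho)$. The $g_i$ are then still independent. So for (2) we may work in one chart, with $g=g_i$.

\emph{Step 1: convergence near the center.} Put $\Gamma_n(v)=(\delta_n(hv)-\rho)/h$. Fix finitely many pairs $(v_j,y_j)$. The union of $B(\rho)$ and the discs $hv_j+B(\rho+hy_j)$ has the form $\{|u|\leq\rho+h\gamma(\arg u)+o(h)\}$, where
$$
\gamma(\theta)=\max\Big\{0,\ \max_j\big(y_j+\langle v_j,e^{i\theta}\rangle\big)\Big\}.
$$
By the coupling and Lemma \ref{deform}, the conditional probability that $\Gamma_n(v_j)>y_j$ for all $j$ tends to $e^{-\gamma_0}$. This is also the probability that $\Gamma(v_j)>y_j$ for all $j$. The functions $\Gamma_n$ are uniformly Lipschitz, so $\Gamma_n\Rightarrow\Gamma$ for locally uniform convergence. The limits in different charts are independent.

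\emph{Step 2: uniqueness near the center.} By Skorokhod's representation, assume that $\Gamma_n\to\Gamma$ locally uniformly, with $\Gamma$ as in Lemma \ref{apex}. Then $\Gamma_n$ has a local maximum tending to $v_*$, and its value tends to $\Gamma(v_*)\geq\Gamma(0)>0$.

Let $v_n\to v'$ be any convergent sequence of local maxima. For each zero $\zeta\in Z_n$ nearest to $hv_n$, consider the function
$$
v\mapsto(\dist(hv,\zeta)-\rho)/h.
$$
It lies above $\Gamma_n$ and touches it at $v_n$. Its gradient has length $1+o(1)$, and its Hessian is $o(1)$ on bounded sets. So every limit of such gradients is a unit supergradient of $\Gamma$ at $v'$.

Since $v_n$ is a local maximum, $0$ is a convex combination of at most three of these gradients. Hence $0$ is a supergradient of $\Gamma$ at $v'$, and $v'=v_*$. The supergradients at $v_*$ form a triangle whose only unit vectors are its vertices. As $0$ is interior to the triangle, all three vertices are approximated by active gradients at $v_n$. Therefore, for large $n$,
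$$
\Gamma_n(v)\leq\Gamma_n(v_n)-c|v-v_n|\qquad\text{for }|v-v_*|\leq1 ,
$$
where $c>0$ depends on $\Gamma$. Two different points cannot both satisfy this inequality. Thus, for any fixed $K>|v_*|$, the function $\Gamma_n$ eventually has exactly one local maximum in $B(K)$.

\emph{Step 3: no other large values.} Divide the circle into a fixed number of arcs of length at most $1/100$, and fix $\epsilon>0$. Apply Lemma \ref{deform} to large multiples of bump functions on these arcs. It gives a constant $K'$ such that, with conditional probability at least $1-\epsilon$, every arc contains the argument of a zero $\zeta$ of $g$ with $\rho<|\zeta|\leq\rho+K'h$.

Given $0<|u|\leq1.95r$, choose such a zero from the arc containing $\arg u$. Then $|u-\zeta|^2\leq|\zeta|^2-r|u|/25$, and so
$$
\delta_g(u)\leq\rho+K'h-|u|/100 .
$$
Hence $\delta_g(u)\leq\rho-h$ for $Kh\leq|u|\leq1.95r$, provided that $K\geq100(K'+1)$. By Lemma \ref{nosecond}, with probability tending to one the same bound holds for $1.95r\leq|u|\leq3\ell$, since $\ell\asymp r^6$.

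The coupling now gives $\delta_n(u)<\rho$ for $Kh\leq|u|\leq3\ell$. Choose $K$ so large that also $\P(|v_*|<K)>1-\epsilon$. Since $\epsilon$ is arbitrary, this and Step 2 prove (2).
\end{proof}

\end{document}
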